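\documentclass{article}

\usepackage[letterpaper, portrait, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\univ}{\mathsf{univ}}
\newcommand{\weak}{\mathsf{weak}}

\title{Promise Problems, Total Functions, and Subgraphs of Hypercubes}
\author{Claude}
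\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the promise can be removed from any two-party communication
problem at the price of an additive constant. For every partial Boolean
function $f$ there is a total function $F$ whose cost is at least that of $f$,
and at most 13 more, in all of the following shared-randomness models at once:
simultaneous message passing (SMP), one-way, bounded-round, and two-way
communication, with classical messages or with quantum messages and no prior
entanglement. Nothing is assumed about the promise, and $F$ is the adjacency
function of a subgraph of a hypercube. Up to this constant, then, graphs and
promise problems obey the same relations between these costs, as long as the
input length is not involved. If $f$ has $n$-bit inputs and we allow a small
constant loss in the error, then $O(n^3)$ input bits suffice to preserve
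classical SMP and one-way lower bounds, and $2^{O(n)}$ suffice for all of the
classical models. As an application we answer a question of Harms (ITCS 2020)
about universal SMP: there are graphs where adjacency costs $c+O(1)$ bits if
the referee sees the shared randomness and $\Omega(2^{c/3})$ bits if the
referee does not.
\end{abstract}

\section{Introduction}

Two players, Alice and Bob, hold inputs $x$ and $y$ and want to compute
$f(x,y)$ with little communication \cite{Yao79}. Often they are given a
\emph{promise}: some pairs $(x,y)$ never occur, so that $f$ is only a partial
function. Does a promise make possible anything that cannot happen without one?
Suppose, for example, that $x$ and $y$ are binary strings which agree either in
at least $2/3$ of their positions or in at most $1/3$. The players can tell
which by comparing one shared random position. We might try to get a total
function by choosing answers for the remaining pairs, but every such choice
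makes the cost grow with the length of the strings \cite{BHH+25}.

We will change the inputs instead. Take a large grid $[q]^d$. Write a random
input of Alice on each point and a random input of Bob on each axis-parallel
line. Call a point \emph{valid} if it satisfies the promise with each of the
$d$ lines through it. Now give Alice a point and Bob a line, and ask whether
the point is valid, lies on the line, and gives $f(x,y)=1$, where $x,y$ are the
inputs written on them. This is a total function. It is hardly more expensive
than $f$, because incidence can be tested with a constant number of bits, and
when a valid point lies on a line the promise holds. On the other hand, the
players now seem to know much more: Alice has a list of just $d$ candidates for
$y$, and the two inputs share all but one of their coordinates. We prove that
this knowledge does not help:

\emph{On a large enough random grid, the new problem is as hard as the old one,
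in every shared-randomness model where a player has a bounded number of ways to
behave.}

Our motivation comes from graphs. Harms \cite{Har20} defined the
\emph{universal SMP} model, where the players each send one message to a
referee who does not see their shared randomness, and showed that a
constant-cost protocol for adjacency gives a graph family a constant-size
probabilistic universal graph and logarithmic-size adjacency labels. Much later
work asks which graphs have constant-cost protocols
\cite{HWZ22,HHH23,FHHH24,FGHH25}. Adjacency is a total function, and one might
hope that totality forces structure which promise problems lack. This is what
happens for decision trees, where the randomized and quantum costs of a total
function are polynomially related and those of a partial function need not be
(see \cite{ABK16}). Our results show that totality forces no such relation
among the usual shared-randomness communication costs, even for subgraphs of
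hypercubes with no 4-cycles.

\subsection{Results}

The \emph{standard models} are universal SMP, weakly-universal SMP (where the
referee sees the shared randomness), $r$-message communication for each
$r \geq 1$ and either first speaker, two-way communication, and the quantum
version of each without prior entanglement. Alice and Bob always share
randomness. For a standard model $\M$, let $\M_\epsilon(f)$ be the least cost
of a protocol for $f$ with error at most $\epsilon$, and let
$\M(f) = \M_{1/3}(f)$. We write $R^\univ$, $R^\weak$, $R^\to$,
$R^\leftrightarrow$ for the two classical SMP costs, the one-way cost from
Alice to Bob, and the two-way cost, and $Q^\to$ for the quantum one-way cost.
We identify a total function with the bipartite graph whose edges are its
1-inputs.

\subparagraph*{Removing the promise.} Our main result is:

\begin{theorem}
\label{thm:main}
For every partial function $f$ and every $0 < \epsilon < 1/2$ there is a total
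function $F$ such that, in every standard model $\M$,
\[
  \M_\epsilon(f) \;\leq\; \M_\epsilon(F) \;\leq\;
  \M_\epsilon(f) + O(\log(1/\epsilon)) \,.
\]
For $\epsilon = 1/3$ the additive term is at most 13. The graph $F$ is a
subgraph of a hypercube and has no 4-cycle.
\end{theorem}

The lower bound is an instance of Theorem \ref{thm:transfer}, which applies to
any model that can be described by finitely many finite tables. Since one
function $F$ serves all models, every separation carries over from promise
problems to graphs:

\begin{corollary}
\label{cor:relations}
Let $\M,\M'$ be standard models and let $\phi$ be nondecreasing. If
$\M(F) \leq \phi(\M'(F))$ for all total $F$, then
$\M(f) \leq \phi(\M'(f)+13)$ for all partial $f$.
\end{corollary}

Likewise, a family of promise problems has constant cost if and only if the
corresponding graphs do. A characterization of the constant-cost subgraphs of
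hypercubes would therefore also be one of the constant-cost promise problems.

\subparagraph*{Input length.} If we accept a small loss in the error, we can
bound the size of $F$. For SMP and one-way lower bounds its inputs are only
polynomially longer than those of $f$, however complicated the promise is.

\begin{theorem}
\label{thm:length}
Let $f$ be a partial function with $n$-bit inputs, let $s \geq 1$ be an
integer, and let $0<\eta<1$. There is a total function $F$ with inputs of
$O(ns^2/\eta^4)$ bits such that, for all $0<\epsilon<1/2$ and
$\M \in \{R^\univ, R^\weak, R^\to\}$,
\[
  \M_\epsilon(F) \geq \min\{ \M_{\epsilon+\eta}(f),\, s \} \,.
\]
With inputs of $n2^{O(s)}/\eta^4$ bits, this holds for all of the classical
standard models. In both cases $F$ is a subgraph of a hypercube with no
4-cycle, and the upper bound of Theorem \ref{thm:main} holds for every
$\epsilon$ and every standard model.
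\end{theorem}

Taking $s=n$ removes the minimum. For subgraphs of hypercubes, the exponential
dependence on $s$ in the second case is necessary (Proposition
\ref{prop:necessary}).

\subparagraph*{Hiding the randomness from the referee.} Harms asked how the
universal cost can be bounded in terms of the weakly-universal cost
\cite[Section 5]{Har20}. There are two easy bounds for an $N$-vertex graph with
weakly-universal cost $c$. Alice can send a whole row of the referee's table,
which costs $2^c$ bits. Or the players can shorten their random string by
Newman's theorem \cite{New91} and send it along, which costs
$O(c + \log\log N)$ bits. We show that neither the exponential nor the
$\log\log N$ term can be avoided.

\begin{theorem}
\label{thm:referee}
For every sufficiently large $c$ there is a subgraph $G$ of a hypercube, with
$N$ vertices, such that
\[
  R^\weak(G) \leq c + O(1)
  \qquad\text{and}\qquad
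  R^\univ(G) = \Omega\big(2^{c/3} + \log\log N\big) \,.
\]
\end{theorem}

\subparagraph*{Quantum messages.} To illustrate how existing results transfer,
we apply our theorems to the partial functions of Gavinsky \emph{et
al.}~\cite{GKK+07} and of Klartag and Regev \cite{KR11}.

\begin{corollary}
\label{cor:quantum}
For arbitrarily large $m$ there is a total function with inputs of
$O(m^2 \log m)$ bits that has $Q^\to = O(\log m)$ and
$R^\to = \Omega(\sqrt m)$. There is also a total function with
$Q^\to = O(\log m)$ and $R^\leftrightarrow = \Omega(m^{1/3})$.
\end{corollary}

For comparison, Gavinsky \cite{Gav26b} recently gave a quadratic gap between
$Q^\to$ and $R^\to$ for a total function.

\subsection{Other Related Work}

\paragraph*{Cheat sheets.} The closest earlier way of removing a promise is the
cheat sheet method of Aaronson, Ben-David, and Kothari \cite{ABK16}, brought to
communication by Anshu \emph{et al.}~\cite{ABB+16}. Gavinsky \cite{Gav26a}
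combined it with fully linear PCPs \cite{BBC+19} to separate two-message
quantum protocols exponentially from classical ones on a total function. Le
Gall \cite{LG26} generalized this to partial functions whose promise is
recognized by a small circuit, and Wang and Wu \cite{WW26} used the approach to
find total functions with efficient protocols and no large monochromatic
rectangles. With a cheat sheet, the players solve several copies of the partial
function and then verify a certificate stored at the address formed by the
answers. This multiplies the cost and uses interaction. Our construction does
neither, and needs no circuit for the promise. Cheat sheets have two advantages
over it: they are explicit, and they keep the inputs short even against two-way
protocols.

\paragraph*{Subgraphs of hypercubes.} Induced subgraphs of hypercubes have a
constant-cost adjacency protocol, by the Hamming distance protocols in
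\cite{HSZZ06,Har20}; our incidence test is of this kind. Arbitrary subgraphs of
hypercubes have no such protocol \cite{EHK22}, although they have
logarithmic-size labels \cite{EHZ23}.

\paragraph*{Techniques.} Our lower bound makes random variables nearly
independent by conditioning on a few others. This idea is known as pinning or
correlation rounding \cite{Mon08,RT12}. Conditioning on random slices of a grid
is how Ishigami \cite{Ish06} and Tao \cite{Tao07} regularize hypergraphs. In
Section \ref{section:referee} we play a fixed referee against random matrices,
in the spirit of the counting arguments of \cite{Har20,HH22}.

\subsection{Notation}

Write $[k] = \{1,\dotsc,k\}$. A partial function is a map
$f : X \times Y \to \{0,1,*\}$ with $X,Y$ finite. Its promise is
$\dom f = f^{-1}(\zo)$, which we assume is nonempty. It has \emph{$n$-bit
inputs} if $|X|,|Y| \leq 2^n$, where $n \geq 1$. The function $\log$ has base
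2, but entropy $H$, mutual information $I$, and relative entropy $D$ use
natural logarithms. Pinsker's inequality bounds total variation distance by
$\sqrt{D/2}$. We often use that, for independent $V_1,\dotsc,V_k$ and any $S$,
\begin{equation}
\label{eq:superadditive}
  \sum_{j=1}^k I(V_j ; S) \leq H(S) \,.
\end{equation}

\section{Communication Models as Menus}
\label{section:menus}

The cost of an SMP protocol is the length of the longer message. In a classical
universal protocol the referee applies one fixed Boolean function to the two
messages; in a weakly-universal protocol this function may depend on the shared
randomness. The cost of an interactive protocol is the worst-case total length
of its messages. Messages may be empty, and the receiver of the last message
gives the output. In a quantum interactive protocol the message lengths depend
only on the shared randomness. A function with $n$-bit inputs has cost at most
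$n$ in every standard model.

We first put these models into a common form.

\begin{definition}
A \emph{rule} is a function $P : A \times B \to [0,1]$, where $A,B$ are finite
nonempty sets. A \emph{menu} $\cP$ is a finite nonempty set of rules. A
\emph{protocol from $\cP$} on $X \times Y$ is a distribution over triples
$(P,\alpha,\beta)$, where $P : A \times B \to [0,1]$ is in $\cP$,
$\alpha : X \to A$, and $\beta : Y \to B$. Its error on $f$ is
\[
  \max_{(x,y) \in \dom f} \; \E_{(P,\alpha,\beta)}
  \big| P(\alpha(x),\beta(y)) - f(x,y) \big| \,,
\]
and $\err_\cP(f)$ is the least error of a protocol from $\cP$.
\end{definition}

Think of $A$ and $B$ as the ways the two players can behave, and of $P$ as the
resulting probability of acceptance. For a standard model $\M$, let
$e_{\M,s}(f)$ be the infimum of the error on $f$ over protocols of cost at most
$s$.

\begin{proposition}
\label{prop:menus}
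Let $\M$ be a standard model and $s \geq 0$. The infimum $e_{\M,s}(f)$ is always
attained. For every $\gamma>0$ there is a finite list of menus, depending only
on $\M,s,\gamma$, such that every partial function $f$ satisfies
\[
  \Big| e_{\M,s}(f) - \min_{\cP \text{ in the list}} \err_\cP(f) \Big|
  \leq \gamma \,.
\]
For classical models we may take $\gamma=0$, with the following upper bounds.
\begin{center}
\begin{tabular}{lccc}
  & $\log|A|$ & $\log|B|$ & total number of rules \\ \hline
  either SMP model & $s$ & $s$ & $2^{4^s}$ \\
  one-way, Alice to Bob & $s$ & $2^s$ & $1$ \\
  other classical models & $2^{s+1}$ & $2^{s+1}$ & $5^{2^{s+1}}$
\end{tabular}
\end{center}
\end{proposition}
\begin{proof}
For classical SMP, the rules are the Boolean functions on $\zo^s \times \zo^s$.
The weakly-universal model has one menu containing all of them, and the
universal model has a separate menu for each. For one-way protocols let
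$A = \zo^s$, $B = \zo^A$, and $P(a,b) = b(a)$. For interactive protocols use one
menu, with a rule for each protocol tree of depth at most $s$ that the model
allows. Every node of the tree is owned by a player, and the owner of a leaf
gives the output. An element of $A$ or $B$ specifies a bit at each node that
the player owns. There are fewer than $2^{s+1}$ possible nodes, and each is
absent, or is a leaf or an internal node with one of two owners.

In quantum SMP the messages are density matrices $a,b$ on $s$ qubits, and the
referee accepts with probability $\mathrm{tr}(E(a \otimes b))$ for an operator
$0 \preceq E \preceq I$. An interactive quantum protocol has one of finitely
many schedules of message lengths. For each schedule, the strategies of each
player are represented by a compact set of matrices of fixed size, and the
acceptance probability is the inner product of the two matrices \cite{GW07}. In
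both cases the acceptance probability is a continuous function on a product of
compact sets that do not depend on $f$. Restricting to sufficiently fine finite
nets changes it by at most $\gamma$, and we form menus as in the classical case.

Finally, by Carath\'eodory's theorem the shared randomness needs at most
$|X||Y|+1$ values. So in every model the infimum is that of a continuous
function on a compact set.
\end{proof}

\section{Removing the Promise}
\label{section:removing}

\subsection{Labeled Grids}

Fix $f : X \times Y \to \{0,1,*\}$ and integers $d,q \geq 2$. The \emph{points}
are the elements $w \in [q]^d$. The \emph{line} through $w$ in direction $i$,
written $w^{(i)}$, is the set of points that agree with $w$ outside coordinate
$i$. There are $q^{d-1}$ lines in each direction.

\begin{definition}
A \emph{labeling} $\lambda$ assigns an element of $X$ to each point and an
element of $Y$ to each line. A point $w$ is \emph{valid} if
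$(\lambda(w),\lambda(w^{(i)})) \in \dom f$ for all $i \in [d]$. For a point $w$
and a line $\ell$, define
\[
  F_\lambda(w,\ell) =
  \begin{cases}
    f(\lambda(w),\lambda(\ell)) & \text{if $w$ is valid and $w \in \ell$,} \\
    0 & \text{otherwise.}
  \end{cases}
\]
\end{definition}

The labeling is part of the definition of the total function $F_\lambda$, so
both players know it. The upper bound holds for every labeling.

\begin{lemma}
\label{lemma:upper}
The graph $F_\lambda$ is a subgraph of a hypercube and has no 4-cycle. In every
standard model,
\[
  \M_\epsilon(F_\lambda) \leq
  \M_\epsilon(f) + 4\lceil \log_{8/5}(1/\epsilon) \rceil + 1 \,.
\]
\end{lemma}
\begin{proof}
Two points lie on at most one common line, so there is no 4-cycle. Represent
points and lines by subsets of $[d] \times [q]$, with
$S(w) = \{(j,w_j) : j \in [d]\}$ and $S(w^{(i)}) = \{(j,w_j) : j \neq i\}$. For
any point $w$ and line $\ell$, the size $t$ of the symmetric difference of
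$S(w)$ and $S(\ell)$ is odd, and $t=1$ exactly when $w \in \ell$. This places
the graph inside a hypercube.

To test incidence, the players use shared randomness to put each element of
$[d] \times [q]$ into one of 4 buckets. Each player computes the parity of the
number of their elements in each bucket, and the test passes if these 4-bit
vectors differ in exactly one position. Their difference is a sum of $t$
independent random unit vectors in $\mathbb{F}_2^4$, so it has weight 1 or 3.
Let $p_t$ be the probability of weight 1. Adding two random unit vectors
switches between the weights with probability $\frac34 \cdot \frac24 = \frac38$,
so $p_1 = 1$ and $p_{t+2} = \frac58 p_t + \frac38(1-p_t) \leq \frac58$.

The protocol for $F_\lambda$ runs the protocol for $f$ on
$(\lambda(w),\lambda(\ell))$ together with
$\lceil \log_{8/5}(1/\epsilon) \rceil$ independent tests. It accepts if the
protocol for $f$ accepts, all tests pass, and $w$ is valid. In SMP, both players
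append their parities and Alice appends a bit for validity. In an interactive
protocol only the sender of the last message needs to do so. If $w$ is valid and
$w \in \ell$, the promise holds and the tests pass, so the error is at most
$\epsilon$. Otherwise the protocol accepts with probability at most $\epsilon$.
\end{proof}

\subsection{Decoupling the Lines Through a Point}

In a protocol for $F_\lambda$, Bob's behavior on a line may depend on the whole
labeling, including the labels of the lines that cross it. The next lemma says
that this dependence cannot be seen from a random point. Given some side
information $\Lambda$, the labels at that point still look fresh, and each line
appears to choose its behavior from its own label alone.

\begin{lemma}
\label{lemma:decoupling}
Let $B$ be a finite set, let $h \geq \max\{1, \ln(|Y||B|)\}$ and
$0<\delta\leq 1$, and suppose $q \geq 4d^4h^2/\delta^4$. For each labeling
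$\lambda$, let $\beta_\lambda$ be any function from lines to $B$. Choose
$\lambda$ and a point $w$ independently and uniformly, and set
\[
  x = \lambda(w), \qquad y_i = \lambda(w^{(i)}), \qquad
  b_i = \beta_\lambda(w^{(i)}) \,.
\]
Then there are a random variable $\Lambda$ and distributions
$\kappa_i(\cdot \mid \Lambda,y)$ on $B$ such that
$(\Lambda,x,y_1,b_1,\dotsc,y_d,b_d)$ is within total variation distance $\delta$
of the following \emph{decoupled} distribution: draw $\Lambda$; draw
$x,y_1,\dotsc,y_d$ uniformly, independently of each other and of $\Lambda$; and
draw each $b_i$ independently from $\kappa_i(\cdot \mid \Lambda,y_i)$.
\end{lemma}
\begin{proof}
For each line $\ell$ let $Z_\ell = (\lambda(\ell),\beta_\lambda(\ell))$, which
has entropy at most $h$. Write $Z_i = Z_{w^{(i)}} = (y_i,b_i)$ and
$Z_{-i} = (Z_j)_{j \neq i}$. For $i \in [d]$ and $c \in [q]$, the \emph{slice}
$Z[i,c]$ is the list of all $Z_\ell$ such that $\ell$ is contained in the
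hyperplane where coordinate $i$ equals $c$. A slice has $(d-1)q^{d-2}$ entries.

Let $T = \lceil dh/\delta^2 \rceil$, and choose $c_{i,j} \in [q]$ for
$i \in [d]$ and $j \in [T]$, uniformly and independently of everything else. For
$t \in \{0,\dotsc,T\}^d$ define
\[
  \Lambda_t = \Big( w,\;
  \big(c_{i,j},\, Z[i,c_{i,j}]\big)_{i \in [d],\, j \leq t_i} \Big) \,.
\]
Finally choose $t \in \{0,\dotsc,T-1\}^d$ uniformly and independently, and let
$\Lambda = (t,\Lambda_t)$.

\begin{claim}
\label{claim:pinning}
For each $i$, $I(Z_i ; Z_{-i} \mid \Lambda) \leq h/T$.
\end{claim}
\begin{proof}[Proof of claim]
Fix $t$, and let $t^+$ be $t$ with coordinate $i$ increased by 1. Let
$\Lambda'_t$ be $\Lambda_t$ with $w_i$ deleted. The line $w^{(i)}$ does not
depend on $w_i$, so $w_i$ is independent of $(\lambda,Z_i,\Lambda'_t)$. Hence
$H(Z_i \mid \Lambda_t) = H(Z_i \mid \Lambda'_t)$, and the same holds for $t^+$.

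Every line $w^{(j)}$ with $j \neq i$ lies in the hyperplane where coordinate $i$
equals $w_i$, so $Z_{-i}$ is determined by $w$ and $Z[i,w_i]$. Also, the
variable $c = c_{i,t_i+1}$ is uniform and independent of
$(\lambda,Z_i,\Lambda'_t)$, just as $w_i$ is. Therefore
\[
  H(Z_i \mid \Lambda_t, Z_{-i})
  \geq H(Z_i \mid \Lambda'_t, w_i, Z[i,w_i])
  = H(Z_i \mid \Lambda'_t, c, Z[i,c])
  = H(Z_i \mid \Lambda_{t^+}) \,.
\]
So $I(Z_i;Z_{-i} \mid \Lambda_t) \leq H(Z_i \mid \Lambda_t) -
H(Z_i \mid \Lambda_{t^+})$. With the other coordinates of $t$ fixed, the sum of
the right side over $t_i = 0,\dotsc,T-1$ telescopes and is at most $h$.
\end{proof}

\begin{claim}
\label{claim:fresh}
For each $i$, $I(y_i ; \Lambda) \leq d^2Th/q$. Also
$I(x ; \Lambda,Z_1,\dotsc,Z_d) \leq dh/q$.
\end{claim}
\begin{proof}[Proof of claim]
Let $C$ consist of $t$ and the $c_{i,j}$ that appear in $\Lambda$, and let $S$
consist of the slices that appear, so that $\Lambda = (C,w,S)$. The variable
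$y_i$ is independent of $(C,w)$, and $w$ is independent of $(\lambda,C,S)$. By
\eqref{eq:superadditive}, with $\ell$ ranging over the lines in direction $i$,
\[
  I(y_i;\Lambda) = I(y_i ; S \mid C,w)
  = \frac{1}{q^{d-1}} \sum_\ell I(\lambda(\ell) ; S \mid C)
  \leq \frac{H(S \mid C)}{q^{d-1}}
  \leq \frac{dT \cdot dq^{d-2} \cdot h}{q^{d-1}} \,.
\]
Next let $Z$ be the list of all $Z_\ell$. Then $(C,w,Z)$ determines
$(\Lambda,Z_1,\dotsc,Z_d)$, and in the same way
\[
  I(x ; C,w,Z) = \frac{1}{q^d} \sum_{u \in [q]^d} I(\lambda(u) ; Z)
  \leq \frac{H(Z)}{q^d} \leq \frac{dq^{d-1}h}{q^d} \,. \qedhere
\]
\end{proof}

Let $\kappa_i(\cdot \mid \Lambda,y)$ be the conditional distribution of $b_i$
given $\Lambda$ and $y_i=y$, chosen arbitrarily when this condition has
probability 0. The relative entropy of the true distribution with respect to the
decoupled one is
\begin{align*}
  D &= \ln|X| + \sum_i \big( \ln|Y| + H(b_i \mid \Lambda,y_i) \big)
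       - H(x,Z_1,\dotsc,Z_d \mid \Lambda) \\
    &= I(x;\Lambda,Z_1,\dotsc,Z_d) + \sum_i I(y_i;\Lambda)
       + \sum_i I(Z_i ; Z_1,\dotsc,Z_{i-1} \mid \Lambda) \\
    &\leq \frac{dh}{q} + \frac{d^3Th}{q} + \frac{dh}{T} \,,
\end{align*}
using the chain rule, the uniformity of $x$ and $y_i$, and the two claims. The
last term is at most $\delta^2$. Since $T \leq 2dh/\delta^2$, the first two
terms sum to at most $4d^4h^2/(\delta^2 q) \leq \delta^2$. So
$D \leq 2\delta^2$, and Pinsker's inequality finishes the proof.
\end{proof}

\subsection{Lower Bound for Random Labelings}

We now show that a random labeling preserves hardness. Valid points may be very
rare, so we weight the points to make their labels follow a hard distribution
for $f$. We can afford this because $\delta$ can be made much smaller than the
reciprocal of the largest weight. After decoupling, Alice faces $d$ independent
samples of Bob's input and behavior. If $d$ is large compared to $\log|A|$, she
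gains little by adapting her choice to those samples.

\begin{theorem}
\label{thm:transfer}
Let $f$ have $n$-bit inputs and let $0<\eta<1$. Consider a finite list of menus
whose sizes sum to $L$, in which every rule has $\log|A| \leq h_A$ and
$\log|B| \leq h_B$, where $h_A,h_B \geq 1$. Let $d = \lceil 2h_A/\eta^2 \rceil$.
Then there are $q$ and a labeling $\lambda$ of $[q]^d$ such that
\[
  \err_\cP(F_\lambda) \geq \err_\cP(f) - \eta
  \qquad\text{for every menu $\cP$ in the list,}
\]
and $F_\lambda$ has inputs of $O\big(d\,(nd + \log h_B + \log\log 4L)\big)$
bits.
\end{theorem}
\begin{proof}
Set
\[
  K = 2^{n(d+1)}, \qquad \delta = \frac{\eta}{12K}, \qquad h = n+h_B, \qquad
  q = \left\lceil \frac{4d^4h^2 \ln(4L)}{\delta^4} \right\rceil .
\]
Then $\log q = O(nd + \log h_B + \log\log 4L)$. There are $q^d$ points and at
most $q^d$ lines, which gives the input length.

Fix a menu $\cP$ in the list and let $e = \err_\cP(f)$. By the minimax theorem
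there is a distribution $\mu$ on $\dom f$ such that
\begin{equation}
\label{eq:hard}
  \E_{(x,y) \sim \mu} \big| P(\alpha(x),\beta(y)) - f(x,y) \big| \geq e
  \qquad\text{for all $P \in \cP$ and all $\alpha,\beta$.}
\end{equation}
Write $\mu(x)$ for its marginal and $\mu(y \mid x)$ for its conditional
probabilities. Define the weight
\[
  \rho(x,y_1,\dotsc,y_d) = |X||Y|^d \, \mu(x) \prod_{i=1}^d \mu(y_i \mid x) \,,
\]
with $\rho=0$ if $\mu(x)=0$. Then $0 \leq \rho \leq K$, and $\rho>0$ implies
that every $(x,y_i)$ is in $\dom f$.

Now fix a rule $P : A \times B \to [0,1]$ in $\cP$. Write
$\loss(x,y,a,b) = |P(a,b)-f(x,y)|$ for $(x,y) \in \dom f$, and define
\[
  \Psi\big(x,(y_i,b_i)_{i \in [d]}\big) = \rho(x,y_1,\dotsc,y_d)
  \left( \min_{a \in A} \frac1d \sum_{i=1}^d \loss(x,y_i,a,b_i) - e + \eta \right),
\]
with $\Psi=0$ when $\rho=0$. Its values lie in $[-K,2K]$. For a labeling
$\lambda$ let
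\[
  V(\lambda) = \min_{\beta} \; \E_{w}\,
  \Psi\Big(\lambda(w), \big(\lambda(w^{(i)}),\beta(w^{(i)})\big)_{i \in [d]}\Big) \,,
\]
where $\beta$ ranges over all functions from lines to $B$ and $w$ is a uniform
point.

\begin{claim}
For a uniformly random labeling, $\E V(\lambda) \geq \eta/4$.
\end{claim}
\begin{proof}[Proof of claim]
Apply Lemma \ref{lemma:decoupling} with $\beta_\lambda$ a minimizer in the
definition of $V(\lambda)$. The expectation of $\Psi$ under the true
distribution is $\E V(\lambda)$. It differs from the expectation under the
decoupled distribution by at most $3K\delta = \eta/4$, so it is enough to show
that the latter is at least $\eta/2$ for each value of $\Lambda$.

Fix $\Lambda$. Under the decoupled distribution $x,y_1,\dotsc,y_d$ are uniform
and independent, so the factor $\rho$ changes the experiment to the following
one: draw $x$ from the marginal of $\mu$, and then, independently for each $i$,
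draw $y_i \sim \mu(\cdot \mid x)$ and $b_i \sim \kappa_i(\cdot \mid \Lambda,y_i)$.
In this experiment let
\[
  W_a = \frac1d \sum_{i=1}^d \loss(x,y_i,a,b_i)
  \qquad\text{and}\qquad
  m(x,a) = \E[W_a \mid x] \,.
\]
We must show $\E \min_a W_a \geq e - \eta/2$. Given $x$, each $W_a$ is an
average of $d$ independent variables in $[0,1]$. By Hoeffding's lemma it is
subgaussian with variance proxy $1/(4d)$, so the usual bound on the expected
maximum of subgaussian variables gives
\[
  \E\Big[ \max_{a} \big(m(x,a) - W_a\big) \;\Big|\; x \Big]
  \leq \sqrt{\frac{\ln|A|}{2d}} \leq \frac{\eta}{2} \,.
\]
It remains to check that $\E_x \min_a m(x,a) \geq e$. Consider the following
strategies for $f$. On input $x$, Alice chooses an $a$ minimizing $m(x,a)$. On
input $y$, Bob picks $i \in [d]$ uniformly and draws
$b \sim \kappa_i(\cdot \mid \Lambda,y)$. Their expected loss under $\mu$ is
exactly $\E_x \min_a m(x,a)$. Bob's strategy is a mixture of functions
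$Y \to B$, so this loss is at least $e$ by \eqref{eq:hard}.
\end{proof}

Changing the label of a point changes $V$ by at most $3K/q^d$, and changing the
label of a line changes $V$ by at most $3K/q^{d-1}$. As $d \geq 2$, the squares
of these bounds sum to $9K^2(q^{-d} + dq^{1-d}) \leq 18K^2d/q$. The bounded
differences inequality \cite{McD89} gives
\[
  \mathbb{P}[V(\lambda) \leq 0]
  \leq \exp\left( -\frac{2(\eta/4)^2 q}{18K^2d} \right)
  = \exp\left( -\frac{\delta^2 q}{d} \right) < \frac1L \,.
\]
There are $L$ pairs $(\cP,P)$, so some labeling $\lambda$ has $V(\lambda)>0$ for
all of them. Fix this labeling.

Suppose a protocol from $\cP$ has error $\epsilon$ on $F_\lambda$. Write
$\rho(w)$ for the weight of the labels at $w$. If $\rho(w)>0$ then $w$ is valid,
so $F_\lambda(w,w^{(i)}) = f(\lambda(w),\lambda(w^{(i)}))$ for all $i$. Every
triple $(P,\alpha,\beta)$ used by the protocol therefore satisfies
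\[
  \E_w \left[ \rho(w) \left( \frac1d \sum_{i=1}^d
  \Big| P\big(\alpha(w),\beta(w^{(i)})\big) - F_\lambda(w,w^{(i)}) \Big|
  - e + \eta \right) \right] \geq V(\lambda) > 0 \,.
\]
When we average over the triples, each absolute value averages to at most
$\epsilon$. So $(\epsilon - e + \eta)\E_w \rho(w) > 0$, and hence
$\epsilon > e-\eta$.
\end{proof}

\subsection{Consequences for the Standard Models}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ have $n$-bit inputs. Only finitely many standard models differ on
protocols of cost at most $n$, so it is enough to prove the lower bound for
finitely many models. We may ignore those with $\M_\epsilon(f)=0$. For each of
the others let $s_\M = \M_\epsilon(f)-1$. Since the optimal error is attained,
$e_{\M,s_\M}(f) > \epsilon$. Choose $0<\eta<1$ so that
$e_{\M,s_\M}(f) > \epsilon+3\eta$ for all of these models. Apply Theorem
\ref{thm:transfer} to all of the menus given by Proposition \ref{prop:menus}
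for the pairs $(\M,s_\M)$, with $\gamma=\eta$. The resulting $F=F_\lambda$ has
\[
  e_{\M,s_\M}(F) \geq e_{\M,s_\M}(f) - 3\eta > \epsilon \,,
\]
so $\M_\epsilon(F) \geq \M_\epsilon(f)$. Lemma \ref{lemma:upper} gives the rest,
since $4\lceil \log_{8/5} 3 \rceil + 1 = 13$.
\end{proof}

Corollary \ref{cor:relations} follows, because
$\M(f) \leq \M(F) \leq \phi(\M'(F)) \leq \phi(\M'(f)+13)$.

\begin{proof}[Proof of Theorem \ref{thm:length}]
Apply Theorem \ref{thm:transfer} to the menus of Proposition \ref{prop:menus}
for the models in question and all costs $t \leq s$, with $\gamma=0$. If
$\M_\epsilon(F) = t \leq s$, then
$e_{\M,t}(f) \leq e_{\M,t}(F)+\eta \leq \epsilon+\eta$, so
$\M_{\epsilon+\eta}(f) \leq t$. This is the lower bound.

In both cases $\log h_B$ and $\log\log 4L$ are $O(s)$ and $d \geq s$, so the
input length is $O(nd^2)$. For SMP and one-way protocols $h_A = s$ and
$d = O(s/\eta^2)$. For all classical models together, $h_A = 2^{s+1}$ and
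$d = O(2^s/\eta^2)$. The remaining statements are Lemma \ref{lemma:upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quantum}]
By \cite{GKK+07} there is a partial function with inputs of $O(m \log m)$ bits,
$Q^\to = O(\log m)$, and $R^\to = \Omega(\sqrt m)$. By error reduction, also
$R^\to_{2/5} = \Omega(\sqrt m)$. Apply Theorem \ref{thm:length} with
$s = \lceil \sqrt m \rceil$, $\epsilon=1/3$, and $\eta=1/15$. By \cite{KR11} the
(discretized) Vector in Subspace problem has $Q^\to = O(\log m)$ and
$R^\leftrightarrow = \Omega(m^{1/3})$. Apply Theorem \ref{thm:main} to it.
\end{proof}

The next standard observation shows that a subgraph of a hypercube with two-way
cost $s$ needs inputs of $2^{\Omega(s)}$ bits.

\begin{proposition}
\label{prop:necessary}
An $N$-vertex subgraph of a hypercube has $R^\leftrightarrow = O(\log\log N)$.
\end{proposition}
\begin{proof}
Each of its subgraphs has average degree at most $\log N$ \cite{Gra70}, so the
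edges can be oriented with out-degrees at most $\log N$. The players hash the
vertices randomly to $6\lceil \log N \rceil$ values and exchange the hashes of
their inputs. They accept if either finds the other's hash among those of their
own out-neighbors.
\end{proof}

\section{Hiding the Randomness from the Referee}
\label{section:referee}

To prove Theorem \ref{thm:referee} we may now use a promise. Our problem
consists of many small instances, each with its own random table, and the
promise is that most have the same answer. A referee who sees the randomness
knows which instance was sampled and can consult its table. We show that any one
fixed referee is of little use for nearly all of the tables.

Let $c \geq 18$, and set
\[
  m = 2^c, \qquad s = \lfloor 2^{c/3-6} \rfloor, \qquad k = 1000 \cdot 4^s \,.
\]
Throughout this section, a \emph{referee} is a function
$U : \zo^s \times \zo^s \to \zo$.

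\begin{definition}
A matrix $J \in \{\pm1\}^{m \times m}$ is \emph{good} for the referee $U$ if,
for all maps $p,p' : [m] \to \zo^s$, the matrix with entries
$J(i,j)\,U(p(i),p'(j))$ has operator norm at most $8\sqrt{sm}$.
\end{definition}

\begin{lemma}
\label{lemma:tables}
There are matrices $J_1,\dotsc,J_k$ such that, for every referee, at least
$0.95k$ of them are good.
\end{lemma}
\begin{proof}
Fix $U$ and choose $J$ uniformly. The unit sphere in $\mathbb{R}^m$ has a
$1/4$-net of size at most $9^m$, and the norm of a matrix $W$ is at most twice
the maximum of $u^\top W v$ over $u,v$ in this net. For fixed $p,p',u,v$, the
sum $\sum_{i,j} J(i,j)U(p(i),p'(j))u_iv_j$ is a combination of independent signs
whose squared coefficients sum to at most 1. It exceeds $4\sqrt{sm}$ with
probability at most $e^{-8sm}$. So $J$ fails to be good with probability at most
$(81 \cdot 4^s e^{-8s})^m \leq 0.02$.

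Choose $J_1,\dotsc,J_k$ independently. By Hoeffding's inequality, more than
$0.05k$ of them fail to be good for $U$ with probability at most
$\exp(-2(0.03)^2k) = \exp(-1.8 \cdot 4^s)$. Take a union bound over the
$2^{4^s}$ referees.
\end{proof}

Fix such matrices and define a partial function $f$ as follows. Alice holds
$x = (i_r,\sigma_r)_{r \in [k]}$ and Bob holds $y = (j_r,\tau_r)_{r \in [k]}$,
where each pair is in $[m] \times \{\pm1\}$. The \emph{vote} of coordinate $r$
is
\[
  v_r = \sigma_r \tau_r J_r(i_r,j_r) \,.
\]
Let $f(x,y)=1$ if more than $2k/3$ votes are $+1$, let $f(x,y)=0$ if more than
$2k/3$ votes are $-1$, and let $f(x,y)=*$ otherwise. Then $R^\weak(f) \leq c+1$:
the shared randomness picks $r$, the players send their $r$-th pairs, and the
referee computes $v_r$.

For the lower bound we first measure how well a fixed referee can correlate with
the votes on uniform inputs.

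\begin{lemma}
\label{lemma:correlation}
Let $U$ be a referee and let $S \subseteq [k]$ be a set of coordinates whose
matrices are good for $U$. Let $x,y$ be uniform and independent on the
coordinates in $S$, and fixed elsewhere. For any functions $\alpha,\beta$ with
values in $\zo^s$,
\[
  \sum_{r \in S} \Big| \E\big[ v_r \, U(\alpha(x),\beta(y)) \big] \Big|
  \leq 16\sqrt{s^3/m} \,.
\]
\end{lemma}
\begin{proof}
Fix $r \in S$. For $i \in [m]$ and $a \in \zo^s$, let
\[
  \phi_i(a) = \E\big[ \sigma_r \mathbf{1}[\alpha(x)=a] \;\big|\; i_r=i \big]
  \qquad\text{and}\qquad
  \theta_i = \sum_a |\phi_i(a)| \,.
\]
Define $\phi'_j(b)$ and $\theta'_j$ in the same way from $\tau_r$, $\beta(y)$,
and $j_r$. Since $x$ and $y$ are independent,
\[
  \E\big[ v_r U(\alpha(x),\beta(y)) \big]
  = \frac{1}{m^2} \sum_{i,j} J_r(i,j) \sum_{a,b} \phi_i(a)\phi'_j(b)U(a,b) \,.
\]
For each $i$ choose $p(i)=a$ with probability $|\phi_i(a)|/\theta_i$
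(arbitrarily if $\theta_i=0$), and let $u_i = \theta_i \sgn \phi_i(p(i))$.
Independently choose $p'(j)$ and define $u'_j$ in the same way. The inner sum
above equals $\E[u_iu'_jU(p(i),p'(j))]$. As $J_r$ is good,
\begin{equation}
\label{eq:one coordinate}
  \Big| \E\big[ v_r U(\alpha(x),\beta(y)) \big] \Big|
  \leq \frac{8\sqrt{sm}}{m^2} \|\theta\|_2\|\theta'\|_2
  \leq 4\sqrt{\frac{s}{m}}
  \left( \frac{\|\theta\|_2^2}{m} + \frac{\|\theta'\|_2^2}{m} \right).
\end{equation}
Given $i_r=i$, the sign $\sigma_r$ is uniform, and the total variation distance
between the distribution of $(\sigma_r,\alpha(x))$ and the product of its
marginals is $\theta_i/2$. By Pinsker's inequality,
$\theta_i^2 \leq 2I(\sigma_r;\alpha(x) \mid i_r=i)$. Averaging over $i$ gives
$\|\theta\|_2^2/m \leq 2I(i_r,\sigma_r;\alpha(x))$. By \eqref{eq:superadditive}
these bounds sum over $r \in S$ to at most $2H(\alpha(x)) \leq 2s$. The same
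holds for Bob, so summing \eqref{eq:one coordinate} proves the lemma.
\end{proof}

\begin{lemma}
\label{lemma:partial referee}
$R^\univ_{2/5}(f) > s$.
\end{lemma}
\begin{proof}
Suppose there is a protocol with referee $U$ and error at most $2/5$. Let
$\Gamma$ be the set of coordinates whose matrices are good for $U$. For
$|t| \leq 1/2$, let $\nu_t$ be the distribution on $(x,y)$ with density
$\prod_{r \in \Gamma}(1+tv_r)$ with respect to the uniform one.

Under $\nu_{1/2}$ the votes are independent. Each is $+1$ with probability $3/4$
in $\Gamma$ and $1/2$ outside, so the expected fraction of $+1$ votes is at
least $0.7375$. By Hoeffding's inequality, $f=1$ with probability at least
$1-\exp(-2(0.07)^2k) \geq 0.99$. Symmetrically, $f=0$ with probability at least
$0.99$ under $\nu_{-1/2}$. So we can fix the shared randomness to get functions
$\alpha,\beta$ for which $g(t) = \E_{\nu_t} U(\alpha(x),\beta(y))$ satisfies
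\begin{equation}
\label{eq:gap}
  g(1/2) - g(-1/2) \geq 2 \cdot 0.99 \cdot \tfrac35 - 1 > \tfrac18 \,.
\end{equation}
Differentiate the density, and write each remaining factor $1+tv_r$ as the
average of $1$ and $1+2tv_r$. With $S$ a uniformly random subset of $\Gamma$ and
$x,y$ uniform, this gives
\[
  g'(t) = 2\, \E_S \, \E_{x,y} \left[ \prod_{r \in \Gamma \setminus S}(1+2tv_r)
  \cdot \sum_{r \in S} v_r \, U(\alpha(x),\beta(y)) \right] ,
\]
where the factor 2 appears because each $r$ is in $S$ with probability $1/2$.
For $|t| \leq 1/2$ the product is a probability density on the coordinates
outside $S$. Conditioning on those coordinates and applying Lemma
\ref{lemma:correlation}, we get
$|g'(t)| \leq 32\sqrt{s^3/m} \leq 32 \cdot 2^{-9} = 1/16$. This contradicts
\eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:referee}]
The function $f$ has inputs of $n = k(c+1)$ bits. Apply the first part of
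Theorem \ref{thm:length} with $s+1$ in place of $s$, with $\epsilon=1/3$, and
with $\eta=1/15$. We get a total function $F$ with $R^\weak(F) \leq c+14$ and,
by Lemma \ref{lemma:partial referee}, $R^\univ(F) \geq s+1 > 2^{c/3-6}$. Its
graph $G$ has $N$ vertices with $\log N = O(ns^2) = 2^{O(s)}$, so also
$s = \Omega(\log\log N)$.

The adjacency problem on $G$ allows either player to hold any vertex. It
contains $F$, so the lower bound applies to it. For the upper bound, each player
uses one more bit to say whether their vertex is a point or a line, and then
plays the corresponding role.
\end{proof}

\section{Discussion and Open Problems}

\subparagraph*{Input length.} Against interactive protocols our inputs are
exponentially long in the cost. This does no harm in the study of constant-cost
communication, but it means that Theorem \ref{thm:main} does not by itself
separate interactive classes defined by polylogarithmic cost. By Proposition
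\ref{prop:necessary}, shorter inputs would require a different kind of graph.

\begin{question}
Does every partial function with $n$-bit inputs have a total function with
$n^{O(1)}$-bit inputs whose cost is the same, up to a constant factor and an
additive constant, in every standard model?
\end{question}

\subparagraph*{Entanglement and private randomness.} Lemma
\ref{lemma:decoupling} needs a bound on the number of Bob's behaviors that is
fixed before the grid is chosen. Unlimited entanglement gives no such bound, and
we do not know whether lower bounds against entangled players transfer. Our
results also say nothing about models without shared randomness, where the
incidence test no longer has constant cost.

\subparagraph*{Explicit graphs.} The labelings in Theorem \ref{thm:transfer} are
chosen at random. It would be interesting to find efficiently computable ones
when the promise itself is efficiently computable.

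\subparagraph*{The referee's exponent.} The largest possible universal cost of a
graph with weakly-universal cost $c$ lies between $\Omega(2^{c/3})$ and $2^c$.
We have not determined the exponent. By Theorem \ref{thm:main}, it is enough to
determine it for promise problems.

\begin{question}
Are there graphs with weakly-universal cost $c$ and universal cost
$2^{(1-o(1))c}$?
\end{question}

\end{document}
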